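\documentclass[10pt, reqno]{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\newtheorem{intcoro}[intthm]{Corollary}

\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\code}[1]{\ulcorner #1\urcorner}

\title{Diophantine sets over polynomial rings\\ of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R$ be an integral domain of characteristic zero. We prove that $\Zz[t]$ is a Diophantine subset of $R[t]$, with a definition independent of $R$. If $R$ has finite transcendence degree, we determine all Diophantine sets over $R[t]$. In particular, we obtain the analogue of the Davis--Putnam--Robinson--Matiyasevich theorem for $\Qb[t]$. We also show that $\Qb$ is Diophantine over $\Cc[t]$. The proofs rest on descent for equations of Markoff--Hurwitz type and on two specializations of their solutions.
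\end{abstract}

\section{Introduction}

Let $R$ be an integral domain of characteristic zero. A subset of $R[t]^n$ is called {\sl Diophantine} if it is a coordinate projection of the solution set of a finite system of polynomial equations over $R[t]$. The theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat70} identifies the Diophantine sets over $\Zz$ with the recursively enumerable (r.e.) ones, and Denef \cite{Den78b} proved the same for $\Zz[t]$. This paper treats the corresponding problem for general rings of coefficients, e.g., for $R=\Qb$. It is known that $\Zz$ is always Diophantine over $R[t]$ (cf. \cite{Den78a}, \cite{Shl90}). We begin by showing that this is true of the whole ring $\Zz[t]$.

\begin{intthm}[Thm. \ref{main}]\label{thmA}
There is a finite system of polynomial equations over $\Zz[t]$ which gives a Diophantine definition of $\Zz[t]$ in $R[t]$ for every integral domain $R$ of characteristic zero. Consequently every r.e. subset of $\Zz[t]^n$ is Diophantine over $R[t]$.
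\end{intthm}

Diophantine definitions of $\Zz[t]$, and analogues of Denef's theorem, were obtained by Zahidi \cite{Zah00} for rings of integers of totally real number fields and by Demeyer \cite{Dem10} for recursive subrings of number fields. Degroote and Demeyer \cite{DD14} treated algebraic extensions of $\Qq$ which satisfy certain computability conditions and embed into $\Rr$ or into a finite extension of $\Qq_p$ with $p$ odd; see also \cite{MS22}. The approach of \cite{Dem10} and \cite{DD14} defines the degree of a polynomial through the isotropy of quadratic forms over the rational function field. By Tsen's theorem this tool is not available over an algebraically closed field. To our knowledge the cases $R=\Qb$ and $R=\Cc$ have remained open.

We use instead the equation
$$x^2+y^2+z^2+txy+tyz+(t^2-2)xz+Hxyz=1,$$
where $H\in R[t]$ is a parameter, and variants of it in more unknowns. For $\deg H\ge 3$ the descent of Markoff \cite{Mar80} and Hurwitz \cite{Hur07} (cf. \cite{CKV21} for polynomial rings) shows that every solution arises from a trivial one by a word in three involutions. Modulo $H$ the involutions become reflections, and the words evaluate polynomials with integer coefficients. For suitable $H$ the value of a solution at $t=2$ determines the word. The observation that a discrete group of automorphisms can induce a large group of translations near a special locus appears in the work of Lesieutre \cite{Les18} and of Dinh and Oguiso \cite{DO19}. We take the use of the Pell equation from \cite{Den78a}, and the recovery of a polynomial from a congruence and a degree bound from \cite{Dem10}.

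Our second theorem describes all Diophantine sets. We call a subset of $R[t]^n$ {\sl listable} if it is the union of an r.e. family of sets, each given by a bound on the degrees and by a Diophantine condition over $R$ on the coefficients. The whole family may involve only finitely many parameters from $R$ (cf. Definition \ref{listable}).

\begin{intthm}[Thm. \ref{dprm}]\label{thmB}
Let $R$ be an integral domain of characteristic zero whose field of fractions has finite transcendence degree over $\Qq$. For $\Sigma\subset R[t]^n$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\Sigma$ is Diophantine over $R[t]$.
\item[(b)] $\Sigma$ is listable.
\end{enumerate}
\end{intthm}

No computability assumption on $R$ is needed. For example, the relations $\deg f\le \deg g$, $g=f'$ and $h=f\circ g$ are Diophantine over all these rings. For rings of algebraic numbers the theorem takes a more familiar form.

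\begin{intcoro}[Cor. \ref{galois}]
Let $L$ be an r.e. subring of $\Qb$ which is stable under $\Gal(\Qb/\Qq)$, e.g., $\Qb$, $\Qq^{\rm ab}$ or the ring of all algebraic integers. Let $l\ge 1$. For $\Sigma\subset L[t_1,\dots,t_l]^n$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\Sigma$ is Diophantine over $L[t_1,\dots,t_l]$.
\item[(b)] $\Sigma$ is r.e. and stable under $\Gal(\Qb/\Qq(\alpha))$ for some $\alpha\in L$.
\end{enumerate}
\end{intcoro}

Theorem \ref{thmB} does not cover $\Cc[t]$, and we do not know whether it holds for this ring. We can, however, determine its Diophantine sets of constants.

\begin{intthm}[Thm. \ref{closed}]
Let $k$ be an algebraically closed field of characteristic zero.
\begin{enumerate}
\item[(a)] If $k_0\subset k$ is an algebraically closed subfield of finite transcendence degree, then $k_0$ and $k_0[t]$ are Diophantine over $k[t]$.
\item[(b)] For $\Sigma\subset k^n$ the following are equivalent:
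\begin{enumerate}
\item[(i)] $\Sigma$ is Diophantine over $k[t]$.
\item[(ii)] $\Sigma$ is the union of an r.e. family of constructible sets defined over a fixed finitely generated subfield of $k$.
\end{enumerate}
\end{enumerate}
\end{intthm}

In geometric terms, there is a one-parameter family of affine schemes over the affine line, defined over $\Qq$, in which every algebraic member has a section while no transcendental member has one (cf. Corollary \ref{sections}).

\medskip\noindent
{\bf Structure of the paper.} Section 2 recalls the facts on Diophantine sets which we use and contains a computation with reflection groups. In Section 3 we solve the Markoff--Hurwitz equations over $R[t]$ and study their specialization at $t=2$. Theorem \ref{thmA} is proved in Section 4, together with a Diophantine description of the evaluation of polynomials. Section 5 derives the remaining results.

\section{Preliminaries}

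\subsection*{Notation}
Rings are commutative with $1$. We put $\Nn=\{0,1,2,\dots\}$ and $\deg 0=-\infty$. For a ring $\Lambda$ the standard basis of $\Lambda^m$ is $e_1,\dots,e_m$. If $x\in\Lambda^m$ and $I\subset\{1,\dots,m\}$, then $x_I:=\prod_{i\in I}x_i$. For every $n$ we fix a computable bijection $P\mapsto\code{P}$ from $\Zz[Y_1,\dots,Y_n]$ onto $\Nn$. We also fix a computable presentation of $\Qb$.

\subsection*{Diophantine sets}
Over an integral domain the class of Diophantine sets is closed under finite unions, finite intersections, products and projections. The relation $f\equiv g \pmod h$ is Diophantine. Suppose that a set $\Sigma_R\subset R[t]^n$ is given for every integral domain $R$ of characteristic zero. We call it {\sl uniformly Diophantine} if a single system of equations with coefficients in $\Zz[t]$ defines it for all $R$.

\begin{thm}[Denef, \cite{Den78b}]\label{denef}
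Every r.e. subset of $\Zz[t]^n$ is Diophantine over $\Zz[t]$.
\end{thm}

\begin{defi}\label{listable}
Consider pairs $(F,\Psi)$, where $F\in\Zz[X_1,\dots,X_N,t]^n$ and $\Psi$ is a finite subset of $\Zz[Y_1,\dots,Y_r,X_1,\dots,X_N]$. Here $n$ and $r$ are fixed, and $N$ depends on the pair. For $a\in R^r$ put
$$\Sigma_a(F,\Psi):=\{F(b,t):\ b\in R^N,\ \psi(a,b)=0\mbox{ for all }\psi\in\Psi\}.$$
A subset of $R[t]^n$ is {\bf listable} if, for some $r$ and some $a\in R^r$, it is the union of the sets $\Sigma_a(F,\Psi)$ over an r.e. set of pairs.
\end{defi}

\begin{lemm}\label{easy}
Every Diophantine subset of $R[t]^n$ is listable.
\end{lemm}

\begin{proof}
The defining equations have coefficients in $\Zz[a][t]$ for some $a\in R^r$. For $d\in\Nn$ replace every variable by a polynomial of degree at most $d$ with indeterminate coefficients, and compare the coefficients of the powers of $t$. This yields a pair $(F_d,\Psi_d)$, computable from $d$. The given set is the union of the sets $\Sigma_a(F_d,\Psi_d)$.
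\end{proof}

\subsection*{Reflection groups}
A {\sl Gram matrix} over a ring $\Lambda$ is a symmetric $m\times m$ matrix $A=(a_{ij})$ with $a_{ii}=2$ for all $i$. It defines the bilinear form $\langle x,y\rangle=\sum_{i,j} a_{ij}x_iy_j$ on $\Lambda^m$. If $\langle r,r\rangle=2$, then $s_r(v):=v-\langle v,r\rangle r$ is an isometry whose square is the identity. We write $s_i:=s_{e_i}$ and let $W(A)$ be the group generated by $s_1,\dots,s_m$.

\begin{lemm}\label{transl}
Let $\delta\in\Lambda^m$ satisfy $A\delta=0$, and assume that $e_m-\delta\in W(A)e_p$ for some $p$. Let $M$ be the additive group generated by $W(A)e_p$.
\begin{enumerate}
\item[(a)] For every $\mu\in M$ the map $T_\mu: v\mapsto v+\langle v,\mu\rangle\delta$ lies in $W(A)$.
\item[(b)] If $c\in\Lambda$ and $ce_i\in M$, then $a_{ij}ce_j\in M$ for all $j$.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $r=e_m-\delta$. Then $s_r$ is conjugate to $s_p$ under $W(A)$, so it lies in $W(A)$. As $\delta$ is orthogonal to all vectors,
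$$s_rs_m(v)=s_r\bigl(v-\langle v,r\rangle(r+\delta)\bigr)=v-\langle v,r\rangle\delta=T_{-r}(v).$$
For the same reason $T_\mu T_\nu=T_{\mu+\nu}$ and $wT_\mu w^{-1}=T_{w\mu}$ for $w\in W(A)$. This gives (a). For (b) note that $M$ is stable under $1-s_j$ and that $(1-s_j)(ce_i)=a_{ij}ce_j$.
\end{proof}

We need two particular Gram matrices. The first one is
$$A_*:=\begin{pmatrix}2&t&t^2-2\\ t&2&t\\ t^2-2&t&2\end{pmatrix}$$
over $\Zz[t]$. The second one is the matrix $C_n=(c_{ij})$ of size $m=n+3$ over $\Zz[Y_1,\dots,Y_n]$. With $p=n+1$ and $q=n+2$, its entries above the diagonal are
\begin{gather*}
c_{ij}=0\quad (i<j\le n),\qquad c_{jp}=c_{jm}=Y_j,\quad c_{jq}=1\quad (j\le n),\\
c_{pq}=c_{qm}=1,\qquad c_{pm}=2.
\end{gather*}

\begin{lemm}\label{orbits}
\begin{enumerate}
\item[(a)] For every $P\in\Zz[t^2]$ the orbit $W(A_*)e_2$ contains a vector with last coordinate $tP$.
\item[(b)] For every $P\in\Zz[Y_1,\dots,Y_n]$ the orbit $W(C_n)e_q$ contains a vector with last coordinate $P$.
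\end{enumerate}
\end{lemm}

\begin{proof}
(a) The vector $\delta=(1,-t,1)$ satisfies $A_*\delta=0$, and $e_3-\delta=-e_1+te_2=s_2s_1e_1$. Thus Lemma \ref{transl} applies to the group $M$ generated by $W(A_*)e_1$. If $ce_1\in M$, then $tce_2\in M$ and $t^2ce_1\in M$. Hence $Pe_1\in M$, and $T_{Pe_1}(e_2)=e_2+tP\delta$ is the required vector.

(b) The columns of $C_n$ with indices $p$ and $m$ agree. Thus Lemma \ref{transl} applies with $\delta=e_m-e_p$. If $ce_p\in M$ and $j\le n$, then successively $ce_q$, $ce_j$ and $Y_jce_p$ lie in $M$. Hence $Pe_p\in M$, and we take $T_{Pe_p}(e_q)=e_q+P\delta$.
\end{proof}

\section{Markoff--Hurwitz equations}

{\em In this section and in the following ones $R$ denotes an integral domain of characteristic zero.}
\medskip

Let $m\ge 2$, let $A$ be an $m\times m$ Gram matrix over a ring $\Lambda$, and let $H\in\Lambda$. We study the equation $\Phi_{A,H}(x)=1$, where
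$$\Phi_{A,H}(x):=\sum_i x_i^2+\sum_{i<j}a_{ij}x_ix_j+\sum_{|I|\ge 3}H^{|I|-2}x_I.$$
For every $i$ write $\Phi_{A,H}=x_i^2+B_ix_i+E_i$ with $B_i$ and $E_i$ independent of $x_i$. Let $\sigma_i:\Lambda^m\to\Lambda^m$ be the map which replaces $x_i$ by $x_i':=-x_i-B_i(x)$ and keeps the other coordinates. It is an involution and preserves $\Phi_{A,H}$. If $\Phi_{A,H}(x)=1$, then
\begin{equation}\label{vieta}
x_ix_i'=E_i(x)-1.
\end{equation}
For $H=0$ the map $\sigma_i$ is the reflection $s_i$ of Section 2.

\begin{defi}
A {\bf path} of length $\ell\ge 0$ is a sequence $\gamma=(\varepsilon;i_0,\dots,i_\ell)$ with $\varepsilon=\pm1$, $i_\nu\in\{1,\dots,m\}$ and $i_\nu\ne i_{\nu+1}$ for $\nu<\ell$. We attach to it the solution
$$x_\gamma(A,H):=\sigma_{i_\ell}\cdots\sigma_{i_1}(\varepsilon e_{i_0})$$
of the equation $\Phi_{A,H}=1$.
\end{defi}

Since $\sigma_i^2=1$ and $\sigma_i(\varepsilon e_i)=-\varepsilon e_i$, every vector obtained from some $\pm e_i$ by a word in $\sigma_1,\dots,\sigma_m$ has the form $x_\gamma(A,H)$. The coordinates of $x_\gamma(A,H)$ are polynomials in the $a_{ij}$ and in $H$, with integer coefficients depending only on $\gamma$. Thus the formation of $x_\gamma(A,H)$ commutes with ring homomorphisms.

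\begin{prop}\label{descent}
Let $A$ be a Gram matrix over $R[t]$ and let $H\in R[t]$. Assume that
\begin{equation}\label{degrees}
1\le\deg a_{ij}<\deg H\quad\mbox{for all } i\ne j.
\end{equation}
Then every $x\in R[t]^m$ with $\Phi_{A,H}(x)=1$ equals $x_\gamma(A,H)$ for some path $\gamma$.
\end{prop}

\begin{proof}
Let $S=\{j:x_j\neq0\}$ and $d_j=\deg x_j$. We use induction on $\sum_{j\in S}(1+d_j)$. The set $S$ is not empty. If $|S|=1$, then $x=\pm e_i$ for some $i$.

Assume that $|S|\ge2$ and choose $i\in S$ with $d_i$ maximal. Apart from the squares, the non-zero terms of $\Phi_{A,H}(x)$ are indexed by the subsets $I\subset S$ with $|I|\ge2$. By \eqref{degrees} the degree of the coefficient of $x_I$ is positive and increases strictly with $|I|$. Hence the term with $I=S$ has strictly larger degree than the other ones, and this degree $D$ satisfies $D>\sum_{j\in S}d_j$. As $\Phi_{A,H}(x)=1$, some square must have degree at least $D$. Therefore
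$$2d_i\ge D>\sum_{j\in S}d_j.$$
In particular $d_i>d_j\ge 0$ for all $j\in S\setminus\{i\}$. It follows that every term of $E_i(x)-1$ has degree less than $2d_i$. By \eqref{vieta} we have $x_i'=0$ or $\deg x_i'<d_i$. The induction hypothesis applies to $\sigma_i(x)$, and the assertion for $x$ follows.
\end{proof}

Define $U_n\in\Zz[t]$ for $n\in\Zz$ by $U_0=0$, $U_1=1$ and $U_{n+1}+U_{n-1}=tU_n$. Then $U_{-n}=-U_n$ and $U_n(2)=n$. For $n\ge1$ the polynomial $U_n$ is monic of degree $n-1$. The case $m=2$ of the proposition is a form of Denef's lemma on the Pell equation (cf. \cite{Den78a}).

\begin{coro}\label{pell}
Let $u\in R[t]$. The equation $u^2+tuv+v^2=1$ has a solution $v\in R[t]$ if and only if $u=U_n$ for some $n\in\Zz$.
\end{coro}

\begin{proof}
The recursion gives $U_n^2-tU_nU_{n-1}+U_{n-1}^2=1$, so for $u=U_n$ we can take $v=-U_{n-1}$. For the converse apply Proposition \ref{descent} with $m=2$, $a_{12}=t$ and $H=t^2$. The set of pairs $(U_a,U_b)$ with $a+b=\pm1$ contains $\pm e_1$ and $\pm e_2$. It is stable under $\sigma_1$ and $\sigma_2$, because $-U_{-b\pm1}-tU_b=U_{-b\mp1}$. Hence it contains every solution.
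\end{proof}

We now turn to an equation over $\Zz$. Let $A_0$ be the $m\times m$ matrix with all entries equal to $2$. Put $h:=2^{m+1}$ and
$$\bar x_\gamma:=x_\gamma(A_0,h)\in\Zz^m.$$

\begin{lemm}\label{growth}
\begin{enumerate}
\item[(a)] If $\gamma$ has length $\ell$, then some coordinate of $\bar x_\gamma$ has absolute value at least $\ell+1$.
\item[(b)] The map $\gamma\mapsto\bar x_\gamma$ is injective.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $x\in\Zz^m$ satisfy $\Phi_{A_0,h}(x)=1$. Choose $i$ with $|x_i|$ maximal and let $j\ne i$. We claim that the new coordinate $x_j'$ of $\sigma_j(x)$ satisfies $|x_j'|>|x_i|$. Put $J=\{l\ne j:x_l\ne0\}$. Then $i\in J$ and
\begin{equation}\label{newcoord}
-x_j'=x_j+2\sum_{l\in J}x_l+\sum_{I\subset J,\ |I|\ge2}h^{|I|-1}x_I.
\end{equation}

{\bf Case A}: $J=\{i\}$. The equation reads $(x_i+x_j)^2=1$, so $|x_j|<|x_i|$. Hence $|x_j'|=|x_j+2x_i|>|x_i|$.

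{\bf Case B}: $|J|\ge2$. Let $N=h^{|J|-1}|x_J|$ be the absolute value of the term with $I=J$ in \eqref{newcoord}. Note that $|x_j|\le|x_i|\le|x_J|\le N/h$. There are fewer than $2^{m-1}$ other terms, and each has absolute value at most $2N/h$. Hence
$$|x_j'|\ge N-2^mN/h=N/2>N/h\ge|x_i|.$$

This proves the claim. Now let $\gamma=(\varepsilon;i_0,\dots,i_\ell)$. By the claim and induction on $\ell$, the coordinate of $\bar x_\gamma$ with index $i_\ell$ is the only one of maximal absolute value, and this absolute value is at least $\ell+1$. We obtain (a). Moreover $\bar x_\gamma$ determines $i_\ell$, and $\ell=0$ if and only if the maximum is $1$. If $\ell=0$, then $\bar x_\gamma=\varepsilon e_{i_0}$ determines $\gamma$. Otherwise $\sigma_{i_\ell}(\bar x_\gamma)$ is the vector attached to $(\varepsilon;i_0,\dots,i_{\ell-1})$, and (b) follows by induction.
\end{proof}

\begin{defi}
A pair $(A,H)$ over $R[t]$ is {\bf admissible} if it satisfies \eqref{degrees} and its value at $t=2$ is $(A_0,2^{m+1})$.
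\end{defi}

\begin{coro}\label{rigid}
Let $(A,H)$ be admissible and let $x\in R[t]^m$ satisfy $\Phi_{A,H}(x)=1$. There is a unique path $\gamma$ with $x(2)=\bar x_\gamma$, and for this path $x=x_\gamma(A,H)$.
\end{coro}

\begin{proof}
By Proposition \ref{descent} we have $x=x_\gamma(A,H)$ for some $\gamma$. Evaluation at $t=2$ gives $x(2)=\bar x_\gamma$. As $\Zz\to R$ is injective, uniqueness follows from Lemma \ref{growth}(b).
\end{proof}

\section{Polynomials with integer coefficients}

The definition of $\Zz[t]$ uses three equations. The first produces an integer which bounds the degree of the given polynomial $f$. The second turns this integer into a monic polynomial $u\in\Zz[t]$ of large degree. The third says that $f$ has integer coefficients modulo $u$, up to a factor $t$.

\begin{thm}\label{main}
\begin{enumerate}
\item[(a)] The subset $\Zz[t]$ of $R[t]$ is uniformly Diophantine.
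\item[(b)] Every r.e. subset of $\Zz[t]^n$ is uniformly Diophantine.
\end{enumerate}
\end{thm}

\begin{proof}
For $f\in R[t]$ put
$$g:=1+t^2(t^2-4)f,\qquad H:=t^4g.$$
Let $\mathcal D$ be the set of all $f\in R[t]$ for which there exist $x,y\in R[t]^3$ and $u,v\in R[t]$ with
\begin{align}
&\Phi_{A_*,H}(x)=1, && x_3\equiv tg\pmod{H},\label{d1}\\
&u^2+tuv+v^2=1, && u\equiv 2(x_1^2+x_2^2+x_3^2)+2\pmod{t-2},\label{d2}\\
&\Phi_{A_*,u}(y)=1, && y_3\equiv tf\pmod{u}.\label{d3}
\end{align}
This set is uniformly Diophantine. We show that
$$\Zz[t^2]\subset\mathcal D\subset\Zz[t].$$
Then $\Zz[t]=\mathcal D+t\mathcal D$, which gives (a).

Let $f\in\Zz[t^2]$. Then $g\in\Zz[t^2]$ as well. By Lemma \ref{orbits}(a) there are paths $\gamma$ and $\gamma'$ such that $x_\gamma(A_*,0)$ and $x_{\gamma'}(A_*,0)$ have last coordinates $tg$ and $tf$, respectively. The vector $x:=x_\gamma(A_*,H)$ lies in $\Zz[t]^3$ and is congruent to $x_\gamma(A_*,0)$ modulo $H$. So \eqref{d1} holds. Put $N=\sum_i x_i(2)^2$ and $u=U_{2N+2}$. By Corollary \ref{pell} there is a $v$ satisfying \eqref{d2}. Finally $y:=x_{\gamma'}(A_*,u)$ satisfies \eqref{d3}. Thus $f\in\mathcal D$.

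Now let $f\in\mathcal D$, and choose $x,y,u,v$ as above. We have $g(2)=1$, hence $H(2)=16$ and $\deg H\ge4$. So the pair $(A_*,H)$ is admissible. By Corollary \ref{rigid} there is a path $\gamma$ with $x=x_\gamma(A_*,H)$ and $x(2)=\bar x_\gamma$. Let $\ell$ be its length, and let $P\in\Zz[t]$ be the last coordinate of $x_\gamma(A_*,0)$. The entries of $A_*$ have degree at most $2$, so $\deg P\le2\ell$. By \eqref{d1},
$$P\equiv x_3\equiv tg\pmod{t^4g}.$$
Thus $P=tg(1+t^3c)$ for some $c\in R[t]$. The last factor is not zero. We conclude that
\begin{equation}\label{bound}
\deg(tf)<\deg(tg)\le\deg P\le2\ell.
\end{equation}
By Lemma \ref{growth}(a) the integer $N=\sum_ix_i(2)^2$ is at least $\ell+1$. Corollary \ref{pell} gives $u=U_n$ for some $n$, and the congruence in \eqref{d2} gives $n=2N+2$. Hence $u$ is a monic element of $\Zz[t]$ of degree $2N+1\ge2\ell+3$. In particular Proposition \ref{descent} applies to the pair $(A_*,u)$, and shows that $y\in\Zz[t]^3$. By \eqref{d3} and \eqref{bound}, $tf$ is the remainder of $y_3$ on division by $u$. Therefore $tf\in\Zz[t]$ and $f\in\Zz[t]$.

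For (b) take a Diophantine definition over $\Zz[t]$ of the given set (cf. Theorem \ref{denef}), and use (a) to restrict all of its variables to $\Zz[t]$.
\end{proof}

Theorem \ref{main} allows us to prescribe the value of a solution at $t=2$ by an r.e. condition, and thereby to prescribe its path. In this way a single system of equations evaluates all polynomials with integer coefficients in a fixed number of variables.

\begin{prop}\label{evalmod}
Let $n\ge1$. The set of all tuples $(\code{P},g,G,z)$, where $P\in\Zz[Y_1,\dots,Y_n]$, $g\in R[t]^n$ and $G,z\in R[t]$ satisfy
$$G(2)=1\quad\mbox{and}\quad z\equiv P(g)\pmod G,$$
is uniformly Diophantine.
\end{prop}

\begin{proof}
Put $m=n+3$. For a path $\gamma$ let $P_\gamma\in\Zz[Y_1,\dots,Y_n]$ be the last coordinate of $x_\gamma(C_n,0)$. By Lemma \ref{orbits}(b) every element of $\Zz[Y_1,\dots,Y_n]$ occurs in this way. The set
$$\Gamma:=\{(\code{P_\gamma},\bar x_\gamma):\gamma\mbox{ a path}\}\subset\Zz^{1+m}$$
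is r.e., hence uniformly Diophantine by Theorem \ref{main}.

The condition $G(2)=1$ is the congruence $G\equiv1\pmod{t-2}$. Assume that it holds. Define a Gram matrix $A$ and an element $H$ of $R[t]$ by
\begin{align*}
a_{ij}&:=\bigl(c_{ij}(g)+(2-c_{ij}(g))G\bigr)\bigl(1+(t-2)G\bigr)\qquad(i\ne j),\\
H&:=2^{m+1}G\Bigl(1+(t-2)\prod_{i<j}a_{ij}\Bigr).
\end{align*}
These are fixed polynomial expressions in $g$, $G$ and $t$. We have $a_{ij}(2)=2$ and $H(2)=2^{m+1}$. The first factor of $a_{ij}$ is non-zero and the second one is non-constant, so $\deg a_{ij}\ge1$. The formula for $H$ then gives $\deg H>\deg a_{ij}$. Hence $(A,H)$ is admissible. Furthermore $A\equiv C_n(g)$ and $H\equiv0$ modulo $G$. For every path $\gamma$ it follows that
\begin{equation}\label{last}
x_\gamma(A,H)_m\equiv P_\gamma(g)\pmod G.
\end{equation}

We claim that $(e,g,G,z)$ belongs to the set in question if and only if there exist $x,w\in R[t]^m$ with
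$$\Phi_{A,H}(x)=1,\quad (e,w)\in\Gamma,\quad x\equiv w\pmod{t-2},\quad z\equiv x_m\pmod G.$$
If $e=\code{P}$ and $z\equiv P(g)\pmod G$, choose $\gamma$ with $P_\gamma=P$. Then $x=x_\gamma(A,H)$ and $w=\bar x_\gamma$ satisfy the four conditions, by \eqref{last}. Conversely, assume that they hold. There is a path $\gamma$ with $e=\code{P_\gamma}$ and $x(2)=w=\bar x_\gamma$. Corollary \ref{rigid} gives $x=x_\gamma(A,H)$, and \eqref{last} gives $z\equiv P_\gamma(g)\pmod G$.
\end{proof}

\section{Classification of Diophantine sets}

Below we use Theorem \ref{main}(b) without further mention for r.e. conditions on integers, on codes $\code{P}$ and on elements of $\Zz[t]$. For instance, the set of pairs $(N,(t-1)^N)$ with $N\in\Nn$ is Diophantine. Note that $(t-1)^N$ takes the value $1$ at $t=2$, so it can serve as the modulus in Proposition \ref{evalmod}.

\begin{lemm}\label{degbound}
Let $\tau=(\tau_1,\dots,\tau_s)\in R^s$ be algebraically independent over $\Qq$, where $s\ge0$. Let $R_\tau$ be the ring of all elements of $R$ which are algebraic over $\Qq(\tau)$. There is a set $\mathcal B\subset R[t]\times\Nn$, Diophantine over $R[t]$, with the following properties.
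\begin{enumerate}
\item[(a)] If $(f,d)\in\mathcal B$, then $f\in R_\tau[t]$ and $\deg f<d$.
\item[(b)] If $f\in R_\tau[t]$, then $(f,d)\in\mathcal B$ for all sufficiently large $d$.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $G=1+(t-2)f$, so that $G(2)=1$. Let $\mathcal B$ be the set of pairs $(f,d)$ such that $G$ divides $P(\tau,t)$ for some non-zero $P\in\Zz[Y_1,\dots,Y_{s+1}]$ of total degree at most $d$. It is Diophantine by Proposition \ref{evalmod}.

Let $(f,d)\in\mathcal B$. As $P(\tau,t)\ne0$, we have $\deg f<\deg G\le d$, and all roots $\rho$ of $G$ are algebraic over $\Qq(\tau)$. From $G(2)=1$ we get $G=\prod_\rho (t-\rho)/(2-\rho)$, the roots being counted with multiplicity. Hence $G$ and $f$ lie in $R_\tau[t]$. This proves (a).

If $f\in R_\tau[t]$, then $G$ is non-zero and algebraic over $\Qq(\tau,t)$. So there is a relation $c_0+c_1G+\dots+c_\nu G^\nu=0$ with $c_i\in\Zz[\tau,t]$ and $c_0\ne0$. Then $G$ divides $c_0$ in $R[t]$, which proves (b).
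\end{proof}

\begin{prop}\label{eval}
Assume that the field of fractions of $R$ has finite transcendence degree over $\Qq$. Then the following sets are Diophantine over $R[t]$:
\begin{enumerate}
\item[(a)] for every $n\ge 1$, the set of all $(\code{P},g,P(g))$ with $P\in\Zz[Y_1,\dots,Y_n]$ and $g\in R[t]^n$;
\item[(b)] the set $R$ of constants.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a transcendence basis $\tau\in R^s$ of the field of fractions. Then $R_\tau=R$. Let $\mathcal B$ be as in Lemma \ref{degbound}.

(a) We have $z=P(g)$ if and only if there are integers $d,\kappa\ge1$ such that $P$ has total degree at most $\kappa$, the pairs $(z,d),(g_1,d),\dots,(g_n,d)$ lie in $\mathcal B$, and
$$z\equiv P(g)\pmod{(t-1)^{\kappa d}}.$$
Indeed, if $z=P(g)$, then any large $d$ and $\kappa$ will do. Conversely, the conditions imply $\deg(z-P(g))<\kappa d$, so the congruence is an equality. They are Diophantine by Proposition \ref{evalmod}.

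(b) A non-constant polynomial is transcendental over $R$. Thus $\theta\in R[t]$ lies in $R$ if and only if $P(\tau,\theta)=0$ for some non-zero $P\in\Zz[Y_1,\dots,Y_{s+1}]$. Now apply (a).
\end{proof}

\begin{thm}\label{dprm}
Assume that the field of fractions of $R$ has finite transcendence degree over $\Qq$. For $\Sigma\subset R[t]^n$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\Sigma$ is Diophantine over $R[t]$.
\item[(b)] $\Sigma$ is listable.
\end{enumerate}
\end{thm}

\begin{proof}
Lemma \ref{easy} gives (a)$\Rightarrow$(b). For the converse let $\Sigma$ be the union of the sets $\Sigma_a(F,\Psi)$ over an r.e. set $\mathcal E$ of pairs, where $a\in R^r$. The number $N$ of auxiliary elements $b_i\in R$ is not bounded, and we replace them by a primitive element. Fix a transcendence basis $\tau\in R^s$. Let $T=(T_1,\dots,T_s)$ and $\Theta$ be new variables.

By a {\sl datum} we mean a pair $(F,\Psi)\in\mathcal E$ in the variables $X_1,\dots,X_N$, together with a non-zero polynomial $D\in\Zz[T]$ and polynomials $Q_1,\dots,Q_N\in\Zz[T,\Theta]$. The data form an r.e. set. Given a datum, write $\Psi=\{\psi_1,\dots,\psi_\nu\}$. Let $\kappa$ be the least positive integer which bounds the total degree in $X$ of all $F_i$ and $\psi_j$. Then
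$$\tilde F_i:=D^\kappa F_i(Q_1/D,\dots,Q_N/D,t),\qquad
\tilde\psi_j:=D^\kappa\psi_j(Y,Q_1/D,\dots,Q_N/D)$$
lie in $\Zz[T,\Theta,t]$ and $\Zz[Y,T,\Theta]$, respectively. We claim that $f\in R[t]^n$ lies in $\Sigma$ if and only if there exist a datum, $\theta\in R$ and $\beta\in R[t]$ such that
\begin{align}
D(\tau)\beta&=\sum_{i=1}^NQ_i(\tau,\theta)t^i,\label{c1}\\
D(\tau)^\kappa f_i&=\tilde F_i(\tau,\theta,t)\qquad(1\le i\le n),\label{c2}\\
0&=\sum_{j=1}^\nu\tilde\psi_j(a,\tau,\theta)t^j.\label{c3}
\end{align}

Let $f=F(b,t)$, where $(F,\Psi)\in\mathcal E$, $b\in R^N$ and $\psi_j(a,b)=0$ for all $j$. Some $\Zz$-linear combination $\theta\in R$ of the $b_i$ is a primitive element of the finite extension $\Qq(\tau,b)/\Qq(\tau)$. Hence $b_i=Q_i(\tau,\theta)/D(\tau)$ for suitable $D$ and $Q_i$. With $\beta=\sum_i b_it^i$ the equations \eqref{c1}--\eqref{c3} hold.

Conversely, assume that they hold. For $1\le i\le N$ let $b_i\in R$ be the coefficient of $t^i$ in $\beta$. As $\theta$ is constant and $D(\tau)\ne0$, equation \eqref{c1} gives $b_i=Q_i(\tau,\theta)/D(\tau)$. Then \eqref{c2} gives $f=F(b,t)$, and \eqref{c3} gives $\psi_j(a,b)=0$ for all $j$. So $f\in\Sigma$, and the claim is proved.

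Each of the $n+2$ equations \eqref{c1}--\eqref{c3} says that a polynomial with integer coefficients, computable from the datum, vanishes at the tuple $(a,\tau,\theta,\beta,f,t)$. The length of this tuple does not depend on the datum. The $(n+2)$-tuples of codes of these polynomials form an r.e. set. By Proposition \ref{eval} the condition in the claim is therefore Diophantine.
\end{proof}

\begin{coro}\label{galois}
Let $L$ be an r.e. subring of $\Qb$ which is stable under $\Gal(\Qb/\Qq)$. Let $l\ge1$. For $\Sigma\subset L[t_1,\dots,t_l]^n$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\Sigma$ is Diophantine over $L[t_1,\dots,t_l]$.
\item[(b)] $\Sigma$ is r.e. and stable under $\Gal(\Qb/\Qq(\alpha))$ for some $\alpha\in L$.
\end{enumerate}
\end{coro}

\begin{proof}
Assume (a). A search through all tuples shows that $\Sigma$ is r.e. Finitely many elements of $L$ occur in the defining equations. The field which they generate has a primitive element $\alpha\in L$, and $\Gal(\Qb/\Qq(\alpha))$ permutes the solutions. This gives (b).

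Assume (b). Put $R=L[t_1,\dots,t_{l-1}]$, $t=t_l$ and $a=(\alpha,t_1,\dots,t_{l-1})$. Let $f\in\Sigma$ and let $c\in L^N$ be its vector of coefficients. From $c$ one can compute finitely many polynomials over $\Zz[\alpha]$ which generate the maximal ideal of $c$ in $\Qq(\alpha)[X_1,\dots,X_N]$. Their common zeros in any field containing $\Qb$ are the conjugates of $c$ over $\Qq(\alpha)$, and all of these lie in $L^N$. Add variables $X_{N+i}$ and the equations $X_{N+i}=t_i$ for $1\le i<l$. We obtain a pair $(F,\Psi)$, computable from $f$, such that $\Sigma_a(F,\Psi)$ is the orbit of $f$ under $\Gal(\Qb/\Qq(\alpha))$. As $\Sigma$ is r.e. and is the union of these orbits, it is listable. Theorem \ref{dprm} gives (a).
\end{proof}

We finally drop the assumption on the transcendence degree and consider algebraically closed fields. In the next theorem an r.e. family of constructible sets over $\Qq(a)$ is one given by an r.e. set of Boolean combinations of equations $\psi(a,X)=0$, where the $\psi$ have integer coefficients.

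\begin{thm}\label{closed}
Let $k$ be an algebraically closed field of characteristic zero.
\begin{enumerate}
\item[(a)] If $k_0\subset k$ is an algebraically closed subfield of finite transcendence degree, then $k_0$ and $k_0[t]$ are Diophantine over $k[t]$.
\item[(b)] For $\Sigma\subset k^n$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\Sigma$ is Diophantine over $k[t]$.
\item[(ii)] For some $r$ and $a\in k^r$, the set $\Sigma$ is the union of an r.e. family of constructible sets over $\Qq(a)$.
\end{enumerate}
\end{enumerate}
\end{thm}

\begin{proof}
The set $k$ is Diophantine over $k[t]$, since it consists of zero and the units. If $\tau$ is a transcendence basis of $k_0$, then $k_0[t]$ is the first projection of the set $\mathcal B$ of Lemma \ref{degbound}. Moreover $k_0=k\cap k_0[t]$. This proves (a).

Assume (i). By Lemma \ref{easy} the set $\Sigma$ is the union of an r.e. family of sets $\Sigma_a(F,\Psi)$. Each of them is contained in $k^n$, so it is the image of $\{b\in k^N:\Psi(a,b)=0\}$ under $b\mapsto F(b,0)$. Effective quantifier elimination for algebraically closed fields gives (ii).

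Assume (ii). We may suppose that every member of the family has the form
$$\{\lambda\in k^n:\ \psi_1(a,\lambda)=\dots=\psi_\nu(a,\lambda)=0,\ \chi(a,\lambda)\ne0\}.$$
Attach to it the integer $\nu$ and the polynomial
$$P(Y,X,Z,t):=Z\chi(Y,X)-1+\sum_{j=1}^\nu\psi_j(Y,X)(t-1)^j$$
in $r+n+2$ variables. A point $\lambda\in k^n$ lies in this member if and only if there is a $c\in k$ with
$$P(a,\lambda,c,t)\equiv0\pmod{(t-1)^{\nu+1}}.$$
The pairs $(\code{P},\nu)$ form an r.e. set. Hence (i) follows from Proposition \ref{evalmod}.
\end{proof}

\begin{coro}\label{sections}
There is an affine scheme $\mathcal X$ of finite type over $\Zz[\lambda,t]$ with the following property. For $b\in\Cc$ let $\mathcal X_b\to\Aa^1_\Cc=\Spec(\Cc[t])$ be its specialization at $\lambda=b$. Then $\mathcal X_b\to\Aa^1_\Cc$ has a section if and only if $b$ is algebraic.
\end{coro}

\begin{proof}
The number $b$ is algebraic if and only if $P(b)\equiv0\pmod{t-1}$ for some non-zero $P\in\Zz[Y_1]$. By Theorem \ref{main} and Proposition \ref{evalmod} this is equivalent to the solvability in $\Cc[t]$ of a fixed system of equations over $\Zz[\lambda,t]$, specialized at $\lambda=b$. Let $\mathcal X$ be the scheme defined by that system.
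\end{proof}

\begin{rema}
The proof of Theorem \ref{dprm} bounds the degree of a polynomial by means of a multiple in $\Zz[\tau,t]$. No finite tuple $\tau$ serves for all elements of $\Cc[t]$, so the argument does not extend to this ring. We do not know whether the set of pairs $(f,d)\in\Cc[t]\times\Nn$ with $\deg f\le d$ is Diophantine over $\Cc[t]$.
\end{rema}

\end{document}
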